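\documentclass[11pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm,mdframed}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}[theorem]{Algorithm}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}

\begin{document}

\title{Rounding Interlacing Families in Quasi-Polynomial Time\\
by Keeping Them Well-Conditioned}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sum of independent random rank-one positive semidefinite matrices always has an
outcome whose norm is at most the largest root of its expected characteristic
polynomial. This theorem of Marcus, Spielman and Srivastava underlies their
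Ramanujan lifts and their solution of the Kadison--Singer problem, but its proof
gives no efficient way to find the outcome. The fastest algorithm we know of that
comes within a factor $1+\eps$ of the root takes time $2^{\tilde O(m^{1/3})}$ for
$m$ summands and fixed $\eps$ \cite{AOSS18}. We achieve the same guarantee
deterministically in time $\exp((\log N/\eps)^{O(1/\eps)})$, where $N$ is the input
length. In particular, for fixed $d$ and $\eps$, every bipartite graph of maximum
degree $d$ can be signed in quasi-polynomial time so that all eigenvalues have
absolute value at most $2\sqrt{d-1}+\eps$. The algorithm combines a low-degree
approximation, like that of well-conditioned determinants \cite{Bar16,BEM19}, with a barrier
function that keeps the expected determinant well-conditioned while the summands
are fixed one at a time.
\end{abstract}

\section{Introduction}

\subsection{Background}

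\subsubsection{Existence through interlacing families}

Let $X_1,\dots,X_m$ be independent random $n\times n$ positive semidefinite (PSD)
matrices, each of rank at most one and finitely supported. Marcus, Spielman and
Srivastava \cite{MSS15a,MSS15b} proved that
\[
f(x)=\E\det\Big(xI-\sum_e X_e\Big)
\]
is real-rooted, and that some outcome has $\|\sum_eX_e\|$ at most the largest root
of $f$. The proof fixes the summands in turn. The conditional expectations form an
\emph{interlacing family}, so at each step some choice does not increase the largest
root.

Two consequences stand out. The edges of any bipartite graph of maximum degree
$d\ge2$ can be signed so that the signed adjacency matrix has norm at most
$2\sqrt{d-1}$; this yields bipartite Ramanujan graphs of every degree. Also, any
decomposition of the identity into small rank-one matrices can be split into nearly
balanced parts; this is Weaver's form \cite{Wea04} of the Kadison--Singer problem.

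\subsubsection{Finding the outcome}

Following the proof requires comparing largest roots of expected characteristic
polynomials. These include the matching polynomials of all graphs, which are
$\#\mathsf P$-hard to compute. Making the method efficient has been a well-known
problem since it appeared. The following results are the closest to ours.
\begin{itemize}
\item Anari, Oveis Gharan, Saberi and Srivastava \cite{AOSS18} estimate the largest
root from the leading coefficients. Every decision made from an estimate incurs an
error, so they decide on large batches of summands by exhaustive search. For fixed
$\eps$ and supports of bounded size, they come within a factor $1+\eps$ of the root
in time $2^{\tilde O(m^{1/3})}$.
\item Cohen \cite{Coh16} constructs bipartite Ramanujan multigraphs in polynomial
time, using a special family whose polynomials can be computed exactly. This does
not sign a prescribed graph.
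\item Mohanty, O'Donnell and Paredes \cite{MOP20} efficiently find signings of norm
$2\sqrt{d-1}+\eps$ for regular graphs in which no ball of radius
$\poly(\log\log n)$ contains two cycles. Bilu and Linial \cite{BL06} construct lifts
with the weaker bound $O(\sqrt{d\log^3 d})$.
\end{itemize}
We know of no algorithm faster than that of \cite{AOSS18} which approaches the
interlacing bound itself on all inputs. We show that batching is unnecessary and
that polylogarithmically many coefficients suffice.

\subsection{Main Results}

\begin{theorem}[sketch]
For every fixed $\eps>0$, a deterministic quasi-polynomial time algorithm finds an
outcome for which $\|\sum_eX_e\|$ is at most $1+\eps$ times the largest root of
$\E\det(xI-\sum_eX_e)$.
\end{theorem}

The guarantee refers to the root of the given instance. Any bound on that root
therefore becomes constructive, up to the factor $1+\eps$.

\begin{corollary}[sketch]
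Fix $d\geq2$ and $\eps>0$. In deterministic quasi-polynomial time one can find
\begin{enumerate}
\item a $2$-lift of any given bipartite graph of maximum degree $d$ whose new
eigenvalues all have absolute value at most $2\sqrt{d-1}+\eps$;
\item a partition for Weaver's problem that meets the bound of \cite{MSS15b} up to a
factor $1+\eps$.
\end{enumerate}
\end{corollary}

The formal statements are in Section~\ref{sec:statement}.

\subsection{Proof Overview}

Our Taylor truncation parallels the work of Boix-Adser\`a, Eldar and Mehraban \cite{BEM19},
which adapts Barvinok's interpolation method \cite{Bar16} to the determinant. They
study $\det((1-z)I+zA)$. For a well-conditioned Hermitian matrix $A$, its roots are
real and stay away from $z=1$. A short Taylor expansion of the logarithm at $z=0$
then determines the value at $z=1$, and the number of terms is governed by the
condition number. They use the resulting low degree to reduce circuit depth.

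For $A=I-\sum_eX_e$, the average of their polynomial is
\[
F(z)=\E\det\Big(I-z\sum_eX_e\Big)=z^nf(1/z).
\]
Here low degree reduces the running time, since $K$ Taylor coefficients of $\log F$
can be computed in time about $m^K$. If the roots of $f$ lie in $[0,1-\delta]$, then
about $1/\delta$ coefficients, up to logarithmic factors, determine the behavior of
$\log F$ near $z=1$. The gap $\delta$ is not given to us, however. It has to survive
$m$ successive decisions. We need a potential function that meets three requirements:
\begin{enumerate}
\item A bound on the potential forces a gap $\delta$ that is inverse polylogarithmic.
\item A summand can be fixed without noticeably raising the potential, provided that
it is only weakly coupled to the largest roots. We call such a summand \emph{safe}.
\item A safe summand exists.
\end{enumerate}
The barrier $\sum_i(1-\lambda_i)^{-1}$ of Batson, Spielman and Srivastava
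\cite{BSS12}, summed over the roots $\lambda_i$ of $f$, satisfies the second
requirement for every summand. But it only forces a gap of order $1/n$. We meet the
three requirements as follows.
\begin{enumerate}
\item We include the term $\delta^q\sum_i(1-\lambda_i)^{-q}$, where $q$ is
logarithmic. Higher powers of the barrier have been used for sparsification
\cite{ALO15,LS15}.
\item When a summand is fixed, we shrink it by a factor $1-2\kappa$, where
$\kappa\approx\eps/8$. The gain from shrinking pays for the nonlinearity of the
potential. Each summand is shrunk once, so this costs $1+O(\eps)$ in total.
\item We also include the slightly superlinear term
$\sum_i(1-\lambda_i)^{-1-\kappa}$. Shrinking pays for this term even when the summand
is not safe. A root at distance $\delta$ from $1$ can make only about $1/\delta$
summands unsafe, while it contributes $\delta^{-1-\kappa}$ to the potential. The extra
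factor $\delta^{-\kappa}$ leaves a safe summand available until half of the summands
have been fixed.
\end{enumerate}
The algorithm itself is a greedy rule; Section~\ref{sec:proof} gives the details.

\begin{mdframed}
\begin{enumerate}
\item Scale the instance so that all roots are at most $1$.
\item Shrink the whole instance by a factor $1-\Theta(\eps/\log m)$.
\item Fix half of the remaining summands, one at a time. Each time choose the summand
and the shrunken outcome that minimize the Taylor truncation of the potential.
\item Return to step 2 until no summand remains.
\end{enumerate}
\end{mdframed}

\subsection{Discussion and Future Work}

We do not obtain polynomial time, and we do not reach the root exactly. Both questions
remain open here. The running time is $2^{N^{o(1)}}$ whenever
$\eps=\omega(\log\log N/\log N)$, but for much smaller $\eps$ the algorithm of
\cite{AOSS18} is faster. Our error is relative to the largest root. Hence the
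corollaries are strongest when the degree of the graph, or the norm bound in Weaver's
problem, is a constant. They do not supersede algorithms that give up a constant
factor in the deviation in order to handle growing degrees or vanishing norms.

Low-order information about matching polynomials can be computed faster than by
enumeration \cite{PR17,YZ26}. This alone would not give polynomial time, because we use
more than logarithmically many coefficients. Our proof also needs independent summands.
An extension to strongly Rayleigh distributions would apply to thin spanning trees
\cite{AO15}.

\section{Preliminaries}

\subsection{Basics}

The roots of a monic real-rooted polynomial $f$ of degree $n$ are written
$\lambda_1(f)\ge\dots\ge\lambda_n(f)$, with multiplicity. Their power sums are
$\tau_j(f)=\sum_i\lambda_i(f)^j$. The norm $\|\cdot\|$ of a matrix is its spectral
norm. Input matrices have rational real and imaginary parts.

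A real polynomial is \emph{real stable} if it has no zero at which every variable has
positive imaginary part. We use the following standard facts; see \cite{MSS15b}. If
$C_1,\dots,C_l$ are PSD, then $\det(xI+\sum_jz_jC_j)$ is real stable. The operators
$1-\partial_{z_j}$ preserve real stability. So does setting a variable to zero, unless
the result is the zero polynomial.

\subsection{Mixed characteristic polynomials}

\begin{definition}[Mixed characteristic polynomial]
For a tuple $B=(B_1,\dots,B_m)$ of $n\times n$ PSD matrices,
\[
\mu[B](x)=\prod_{e=1}^m(1-\partial_{z_e})\,
\det\Big(xI+\sum_ez_eB_e\Big)\Big|_{z=0}.
\]
\end{definition}

This polynomial is monic of degree $n$ and real-rooted. The definition gives
\begin{equation}\label{eq:scaling}
\mu[yB](x)=y^n\mu[B](x/y)\qquad(y>0),
\end{equation}
so scaling all the matrices scales all the roots.

\begin{theorem}[\cite{MSS15b}]\label{thm:mss}
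\begin{enumerate}
\item If $X_1,\dots,X_m$ are independent, finitely supported random PSD matrices of rank
at most one, then $\E\det(xI-\sum_eX_e)=\mu[\E X_1,\dots,\E X_m](x)$. In particular,
$\mu[B](x)=\det(xI-\sum_eB_e)$ when every $B_e$ has rank at most one.
\item If $\sum_eB_e=I$ and $\tr B_e\le\beta$ for all $e$, then
$\lambda_1(\mu[B])\le(1+\sqrt\beta)^2$.
\end{enumerate}
\end{theorem}

\subsection{From leading coefficients to power sums}

The next lemma is the computational tool of \cite{AOSS18}. We include a proof.

\begin{lemma}[Low-order Taylor coefficients]\label{lem:compute}
If $B$ has bit length $N_B$, then $\tau_1(\mu[B]),\dots,\tau_K(\mu[B])$ can be computed
exactly in time $(2m)^K\poly(N_B,K)$.
\end{lemma}

\begin{proof}
Write $\det(xI+Z)=\sum_jx^{n-j}E_j(Z)$. The polynomial $E_j$ is homogeneous of degree $j$
and can be evaluated in polynomial time. Extracting its multilinear coefficients by
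inclusion--exclusion shows that the coefficient of $x^{n-j}$ in $f=\mu[B]$ is
\[
(-1)^j\sum_{|S|=j}\ \sum_{T\subseteq S}(-1)^{j-|T|}E_j\Big(\sum_{e\in T}B_e\Big).
\]
This sum has at most $(2m)^j$ terms. We thus obtain $F(z)=z^nf(1/z)$ modulo $z^{K+1}$.
Since $\log F(z)=-\sum_{j\ge1}\tau_j(f)z^j/j$, Newton's identities give the power sums.
\end{proof}

\section{Expected Determinants and Their Roots}

\subsection{Changing one argument}

As far as the roots are concerned, one argument of $\mu$ acts like a rank-one update,
whatever its rank. This is a standard consequence of stability.

\begin{lemma}[One argument]\label{lem:one}
Fix $e$ and the matrices $B_{e'}$ for $e'\ne e$. Let $f_Y$ be the mixed characteristic
polynomial with the PSD matrix $Y$ in position $e$, and let $h=f_0$. Then
\[
f_Y=h\cdot(1-a_Y),\qquad a_Y(x)=\sum_\nu\frac{w_\nu}{x-\nu},\qquad w_\nu\ge0,
\]
where $\nu$ ranges over the distinct roots of $h$, and $a_Y$ is linear in $Y$. Moreover:
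\begin{enumerate}
\item $\lambda_1(f_Y)\ge\lambda_1(h)\ge\lambda_2(f_Y)\ge\dots\ge\lambda_n(f_Y)\ge
\lambda_n(h)\ge0$.
\item The function $g_Y=a_Y/(1-a_Y)$ equals $\sum_\lambda c_\lambda/(x-\lambda)$, summed
over the distinct roots of $f_Y$, with $c_\lambda\ge0$ and
$\sum_\lambda c_\lambda\le\lambda_1(f_Y)$.
\item $\lambda_1(f_Y)<1$ if and only if $\lambda_1(h)<1$ and $a_Y(1)<1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial
\[
Q(x,z)=\prod_{e'\ne e}(1-\partial_{z_{e'}})
\det\Big(xI+zY+\sum_{e'\ne e}z_{e'}B_{e'}\Big)\Big|_{z_{e'}=0\ (e'\neq e)}
\]
is monic in $x$ and real stable. We have $h(x)=Q(x,0)$ and
$f_Y(x)=h(x)-\partial_zQ(x,0)$. Thus $a_Y=\partial_zQ(x,0)/h(x)$, which is linear in $Y$
and vanishes at infinity.

If $\operatorname{Im}x>0$, every root $\zeta$ of $Q(x,\cdot)$ is nonzero and has
$\operatorname{Im}\zeta\le0$. Hence $a_Y(x)=-\sum_\zeta1/\zeta$ has nonpositive imaginary
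part. By looking near each real pole, we see that the poles of $a_Y$ are simple and have
positive residues. This gives the stated form of $a_Y$.

Let $H$ be the diagonal matrix of the roots of $h$. Choose a real vector $v$ with
$v^T(xI-H)^{-1}v=a_Y(x)$. Then $f_Y(x)=\det(xI-H-vv^T)$, and the interlacing in item 1 is
that of a rank-one update. All roots are nonnegative, by induction on the number of
nonzero arguments, starting from $\mu[0]=x^n$.

The Sherman--Morrison formula gives $g_Y(x)=v^T(xI-H-vv^T)^{-1}v$. Its residues are
nonnegative and sum to $|v|^2\le\|H+vv^T\|$. This is item 2. Item 3 follows from item 1
and the fact that $a_Y$ is nonincreasing on $(\lambda_1(h),\infty)$.
\end{proof}

\subsection{Coupling to the largest roots}

For $f=\mu[B]$, write $a_e$ and $g_e$ for the functions that Lemma~\ref{lem:one}
associates with $Y=B_e$ in position $e$. The quantity $|a_e'(1)|$ measures how strongly
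position $e$ is coupled to roots near $1$.

\begin{lemma}[Total coupling]\label{lem:coupling}
Let $f=\mu[B]$ have roots $\lambda_i<1$. For every $R\subseteq[m]$ and $\Delta>0$,
\[
\sum_{e\in R}|a_e'(1)|\ \le\ \sum_{i:\,1-\lambda_i\le\Delta/2}\frac1{(1-\lambda_i)^2}
\ +\ \frac{4|R|}{\Delta^2}.
\]
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:scaling} at $y=1$. Scaling position $e$ alone has derivative
$-fg_e$, so $-f\sum_eg_e=nf-xf'$. Equivalently,
\[
\sum_{e=1}^mg_e(x)=\sum_{i=1}^n\frac{\lambda_i}{x-\lambda_i}.
\]
Let $c^e_\lambda$ be the residue of $g_e$ at a root $\lambda$. It follows that
$\sum_ec_\lambda^e$ is at most the multiplicity of $\lambda$. Since $0\le a_e(1)<1$,
\[
|a_e'(1)|\le\frac{|a_e'(1)|}{(1-a_e(1))^2}=|g_e'(1)|
=\sum_\lambda\frac{c^e_\lambda}{(1-\lambda)^2}.
\]
Sum this over $e\in R$. For roots within $\Delta/2$ of $1$, use the bound on
$\sum_ec^e_\lambda$. For the other roots, use $\sum_\lambda c^e_\lambda\le1$.
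\end{proof}

\section{Barrier Potentials}\label{sec:barrier}

Throughout this section $0<\kappa<1/2$, $p=1+\kappa$, $\delta>0$, and $q\ge2$ is an
integer with $q2^{-q}\le\kappa$. When $\lambda_1(f)<1$, put
\[
S_s(f)=\sum_i(1-\lambda_i(f))^{-s},\qquad \Phi(f)=S_p(f)+\delta^qS_q(f).
\]
Suppose $f=h(1-a)$ as in Lemma~\ref{lem:one}, with $\lambda_1(h)<1$. Let $\omega$ be the
measure on $(0,\infty)$ that has mass $w_\nu/(1-\nu)$ at the point $D=1-\nu$. Then
$a(1+t)=\int\frac{D}{D+t}\,d\omega(D)$. Define
\[
\alpha_s(a)=\int D^{-s}\,d\omega(D),\qquad \sigma=1-\alpha_0(a).
\]
Thus $\alpha_0(a)=a(1)$ and $\alpha_1(a)=|a'(1)|$. For fixed $h$, every $\alpha_s$ is linear
in $a$. We omit the argument $a$ when it is clear.

If $\sigma>0$, logarithmic differentiation gives $S_1(f)-S_1(h)=\alpha_1/\sigma$, a ratio of
two affine functions of $a$. We show that the exponents $p$ and $q$ obey nearly the same
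formula.

\subsection{A slightly superlinear barrier}

\begin{lemma}[Exponent $1+\kappa$]\label{lem:p}
If $\sigma>0$, then
\[
\frac{p\alpha_p}{\sigma}\ \le\ S_p(f)-S_p(h)\ \le\
\frac{p\alpha_p}{\sigma}\Big(1+\frac\kappa\sigma\Big).
\]
\end{lemma}

\begin{proof}
Let $c=\sin(\pi\kappa)/\pi$ and $\Psi=f'/f-h'/h=-a'/(1-a)$. Applying \eqref{eq:int1} of
Appendix~\ref{app:estimates} to each root of $f$ and of $h$ gives
\begin{equation}\label{eq:frac}
S_p(f)-S_p(h)=c\int_0^\infty t^{-1-\kappa}\big(\Psi(1)-\Psi(1+t)\big)\,dt.
\end{equation}
We split the difference as
\[
\Psi(1)-\Psi(1+t)=\frac{|a'(1)|-|a'(1+t)|}{\sigma}+r(t),\qquad
r(t)=\frac{|a'(1+t)|\,\big(a(1)-a(1+t)\big)}{\sigma\,\big(1-a(1+t)\big)}.
\]
Since $|a'(1+t)|=\int D(D+t)^{-2}d\omega$, equation \eqref{eq:int2} shows that the first
term contributes exactly $p\alpha_p/\sigma$ to \eqref{eq:frac}. The remainder $r(t)$ is
nonnegative, which proves the lower bound.

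For the upper bound, set $u(t)=\int(D+t)^{-1}d\omega$. Then
\[
|a'(1+t)|\le u(t),\qquad a(1)-a(1+t)=t\,u(t),\qquad 1-a(1+t)\ge\sigma.
\]
The measure $\omega$ has total mass less than $1$, so Cauchy--Schwarz gives
\[
r(t)\le\frac{t\,u(t)^2}{\sigma^2}\le\frac t{\sigma^2}\int(D+t)^{-2}\,d\omega(D).
\]
By \eqref{eq:int3}, the remainder contributes at most
$\kappa\alpha_p/\sigma^2\le\kappa p\alpha_p/\sigma^2$ to \eqref{eq:frac}.
\end{proof}

\subsection{A barrier of high exponent}

\begin{lemma}[Exponent $q$]\label{lem:q}
If $\sigma>0$, then $S_q(f)-S_q(h)\ge q\alpha_q/\sigma$. If in addition $\sigma\ge\kappa$
and $\alpha_1\le\kappa/(4q\delta)$, then
\[
S_q(f)-S_q(h)\ \le\ \frac{q\alpha_q}{\sigma}\Big(1+\frac\kappa\sigma\Big)+\delta^{-q}.
\]
\end{lemma}

\begin{proof}
For small $z$ we have the expansions
\[
-\log\frac{f(1-z)}{f(1)}=\sum_{j\ge1}\frac{S_j(f)}{j}z^j,\qquad
a(1-z)=\sum_{j\ge0}\alpha_jz^j,
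\]
and the first also holds for $h$. Comparing the coefficients of $z^q$ in the logarithm of
$f/h=1-a$ yields
\begin{equation}\label{eq:series}
\frac{S_q(f)-S_q(h)}q=\sum_{l=1}^q\frac1{l\sigma^l}
\sum_{\substack{j_1+\dots+j_l=q\\ j_1,\dots,j_l\ge1}}\alpha_{j_1}\cdots\alpha_{j_l}.
\end{equation}
All terms are nonnegative, and the term $l=1$ gives the lower bound.

Now let $l=s+1\ge2$. The inner sum has $\binom{q-1}s$ terms. By Lemma~\ref{lem:moments},
each is at most $\alpha_1^s\alpha_{q-s}$. Splitting the integral that defines $\alpha_{q-s}$
at $D=2\delta$, and using $\alpha_0\le1$, we get
\[
\alpha_{q-s}\le(2\delta)^s\big(\alpha_q+(2\delta)^{-q}\big).
\]
Put $y=2\delta\alpha_1/\sigma$. The hypotheses give $qy\le\kappa/(2\sigma)\le1/2$, and
therefore $(1+y)^q-1\le2qy\le\kappa/\sigma$. So \eqref{eq:series} is at most
\[
\frac{\alpha_q}\sigma+\frac{(1+y)^q-1}{\sigma}\big(\alpha_q+(2\delta)^{-q}\big)
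\le\frac{\alpha_q}\sigma\Big(1+\frac\kappa\sigma\Big)+\frac{\kappa}{\sigma^2}(2\delta)^{-q}.
\]
Multiply by $q$ and use $q2^{-q}\kappa/\sigma^2\le q2^{-q}/\kappa\le1$.
\end{proof}

\subsection{Fixing a safe summand}

\begin{lemma}[One rounding step]\label{lem:step}
Let $f=\mu[B]$ satisfy $\lambda_1(f)<1$. Suppose that $B_e=\E Y$ for a finitely supported
random PSD matrix $Y$, and that position $e$ is safe, meaning that
\begin{equation}\label{eq:safe}
|a_e'(1)|\le\frac{\kappa^2}{4q\delta}.
\end{equation}
Then there is an outcome $Y^*$ of $Y$ such that replacing $B_e$ by $(1-2\kappa)Y^*$ gives a
polynomial $f^*$ with $\lambda_1(f^*)<1$ and $\Phi(f^*)\le\Phi(f)+1$.
\end{lemma}

\begin{proof}
Write $f=h(1-a)$ with $a=a_e=\E a_Y$. Then $\lambda_1(h)<1$ and $\sigma=1-\alpha_0(a)>0$. If
$a=0$, then $a_Y=0$ for every outcome, and $f^*=f$. So assume $a\ne0$.

Define the linear functional $\cL=p\alpha_p+\delta^qq\alpha_q$. The lower bounds in
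Lemmas~\ref{lem:p} and~\ref{lem:q} give
\begin{equation}\label{eq:lower}
\Phi(f)-\Phi(h)\ge\cL(a)/\sigma.
\end{equation}
By linearity,
\[
\E\left[\alpha_0(a_Y)+\sigma\frac{\cL(a_Y)}{\cL(a)}
+\kappa\frac{\alpha_1(a_Y)}{\alpha_1(a)}\right]=1+\kappa.
\]
Choose an outcome $Y^*$ for which the bracket is at most $1+\kappa$. Put
$a^*=(1-2\kappa)a_{Y^*}$, so that $f^*=h(1-a^*)$. Then
\[
\alpha_0(a^*)+\sigma\frac{\cL(a^*)}{\cL(a)}+\kappa\frac{\alpha_1(a^*)}{\alpha_1(a)}
\le(1-2\kappa)(1+\kappa)\le1-\kappa.
\]
The three terms on the left are nonnegative. With $\sigma^*=1-\alpha_0(a^*)$, we conclude that
\[
\sigma^*\ge\kappa,\qquad
\frac{\cL(a^*)}{\sigma^*}\le\Big(1-\frac\kappa{\sigma^*}\Big)\frac{\cL(a)}\sigma,\qquad
\alpha_1(a^*)\le\frac{\alpha_1(a)}\kappa\le\frac\kappa{4q\delta}.
\]
Hence $\lambda_1(f^*)<1$, and the upper bounds in Lemmas~\ref{lem:p} and~\ref{lem:q} apply to
$a^*$. They give
\[
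\Phi(f^*)-\Phi(h)\le\frac{\cL(a^*)}{\sigma^*}\Big(1+\frac\kappa{\sigma^*}\Big)+1
\le\Big(1-\frac{\kappa^2}{(\sigma^*)^2}\Big)\frac{\cL(a)}\sigma+1.
\]
Comparing with \eqref{eq:lower} finishes the proof.
\end{proof}

\section{Main results}

\subsection{Theorem Statement}\label{sec:statement}

The input consists of finitely supported random $n\times n$ PSD matrices $X_1,\dots,X_m$.
Each is given as a list of outcomes with positive rational probabilities. Let
$N\ge\max\{n,m,4\}$ bound the input length, and put
\[
\lambda^*=\lambda_1\big(\mu[\E X_1,\dots,\E X_m]\big).
\]

\begin{theorem}[Quasi-polynomial rounding]\label{thm:main}
There is a deterministic algorithm that, given such an input and $\eps\in(0,1]$, runs in time
\[
\exp\Big(\big(\eps^{-1}\log N\big)^{O(1/\eps)}\Big)
\]
and returns an outcome $X_e^*$ of each $X_e$ such that
\[
\lambda_1\big(\mu[X_1^*,\dots,X_m^*]\big)\le(1+\eps)\lambda^*.
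\]
If all outcomes have rank at most one, this says that $\|\sum_eX_e^*\|\le(1+\eps)\lambda^*$.
\end{theorem}

The following corollaries are proved in Appendix~\ref{app:applications}. For a graph $G$, let
$\rho(G)$ be the largest root of its matching polynomial. For a signing $s$ of its edges, let
$A_s$ be the signed adjacency matrix.

\begin{corollary}[Signings and lifts]\label{cor:sign}
Let $G$ have $n\ge2$ vertices and maximum degree $d\ge2$, and let $\eps\in(0,1]$. In
deterministic time $\exp((d\log n/\eps)^{O(d/\eps)})$ one can find a signing $s$ with
\[
\lambda_{\max}(A_s)\le\rho(G)+\eps\le2\sqrt{d-1}+\eps.
\]
If $G$ is bipartite, the same bound holds for $\|A_s\|$, and hence for the absolute values of all
new eigenvalues of the corresponding $2$-lift.
\end{corollary}

\begin{corollary}[Weaver partitions]\label{cor:weaver}
Let $u_1,\dots,u_m$ be vectors, of total bit length $N$, with $\sum_eu_eu_e^\dagger\preceq I$ and
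$|u_e|^2\le\beta$. Let $2\le r\le m$ and $\eps\in(0,1]$. In deterministic time
$\exp((\log N/\eps)^{O(1/\eps)})$ one can find a partition $T_1,\dots,T_r$ of $[m]$ with
\[
\Big\|\sum_{e\in T_j}u_eu_e^\dagger\Big\|\le(1+\eps)\Big(\frac1{\sqrt r}+\sqrt\beta\Big)^2
\qquad\text{for all }j.
\]
\end{corollary}

\subsection{The truncated potential}

We fix the parameters
\begin{gather*}
k=\lceil8/\eps\rceil,\qquad \kappa=1/k,\qquad J=\lfloor\log_2m\rfloor+1,\qquad \Delta=\kappa/J,
\qquad q=\big\lceil\log_2(8m/\Delta^2)\big\rceil,\\
\delta=\Big(\frac{\kappa^2\Delta^2}{144\,q}\Big)^k,\qquad
K=\Big\lceil\frac4\delta\ln\big(n(16\delta^{-2}+4^q)\big)\Big\rceil.
\end{gather*}
Then $\delta\le\Delta\le\kappa\le1/8$ and $q\ge9$. Both $q$ and $1/\kappa$ are at most $2^{q/2}$, so
$q2^{-q}\le\kappa$, as Section~\ref{sec:barrier} requires.

We have $\Phi(f)=\sum_i\varphi(\lambda_i(f))$, where
\[
\varphi(\lambda)=(1-\lambda)^{-p}+\delta^q(1-\lambda)^{-q}=\sum_{j\ge0}\varphi_j\lambda^j,\qquad
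\varphi_j=\binom{p+j-1}j+\delta^q\binom{q+j-1}j.
\]
The coefficients $\varphi_j$ are positive rationals. Define
\[
P(\lambda)=\sum_{j=0}^K\varphi_j\lambda^j,\qquad
\tilde\Phi(f)=\sum_iP(\lambda_i(f))=\sum_{j=0}^K\varphi_j\tau_j(f).
\]
Unlike $\Phi$, the truncation $\tilde\Phi$ is defined even when $f$ has roots beyond $1$.

\begin{lemma}[Truncation error]\label{lem:trunc}
The polynomial $P$ is increasing on $[0,\infty)$ and satisfies $P\le\varphi$ on $[0,1)$. On
$[0,1-\delta/2]$ it satisfies $\varphi-P\le1/n$.
\end{lemma}

\begin{proof}
The first two claims hold because the coefficients are positive. Let $\xi=1-\delta/4$. If
$0\le\lambda\le1-\delta/2$, then $\lambda\le\xi^2$, and so
\[
\sum_{j>K}\varphi_j\lambda^j\le\xi^K\varphi(\xi)\le e^{-K\delta/4}\,(16\delta^{-2}+4^q)\le1/n.
\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We may assume that some outcome is nonzero. Then $\lambda^*>0$, since the roots of
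$\mu[\E X_1,\dots,\E X_m]$ sum to $\sum_e\tr\E X_e$.

\begin{mdframed}
\begin{algorithm}\label{alg:main}\leavevmode\normalfont
\begin{enumerate}
\item \textbf{Input:} the distributions of $X_1,\dots,X_m$, and $\eps$.
\item \textbf{Initialization:} Compute a rational $t$ with
$\lambda^*\le t\le(1+\kappa)\lambda^*$. Set $\gamma=1/t$, $R=[m]$, and $B_e=\gamma\,\E X_e$ for
all $e$.
\item \textbf{Main:} While $R\ne\emptyset$, run the following phase.
\begin{enumerate}
\item\label{it:scale} Multiply $\gamma$ and every $B_e$ by $1-\Delta$. Set $M=|R|$.
\item\label{it:step} Repeat $\lceil M/2\rceil$ times:
\begin{itemize}
\item For each $e\in R$ and each outcome $X$ of $X_e$, evaluate $\tilde\Phi$ on the mixed
characteristic polynomial obtained by replacing $B_e$ with $(1-2\kappa)\gamma X$.
\item Take a pair $(e,X)$ of minimum value and make that replacement. Set $X_e^*=X$ and remove
$e$ from $R$.
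\end{itemize}
\end{enumerate}
\item \textbf{Output:} $X_1^*,\dots,X_m^*$.
\end{enumerate}
\end{algorithm}
\end{mdframed}

At all times $B_e=\gamma\,\E X_e$ for $e\in R$, and $B_e=(1-2\kappa)\gamma X_e^*$ for $e\notin R$.

\begin{lemma}[The gap is maintained]\label{lem:phase}
If $\lambda_1(\mu[B])\le1$ when a phase begins, then $\lambda_1(\mu[B])\le1-\delta/2$ when it ends.
\end{lemma}

\begin{proof}
Let $f_s$ be the polynomial $\mu[B]$ after step \ref{it:scale} and $s$ iterations of step
\ref{it:step}. Thus $\lambda_1(f_0)\le1-\Delta$. Let $\bar f$ be obtained from $f_0$ by setting to
zero the $M$ arguments that are unfixed when the phase begins. The other arguments do not change
during step \ref{it:step}. Repeated use of Lemma~\ref{lem:one}(1) therefore gives
\begin{equation}\label{eq:dominate}
\lambda_i(\bar f)\le1-\Delta\quad\text{and}\quad\lambda_i(\bar f)\le\lambda_i(f_s)
\qquad\text{for all }i\text{ and }s.
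\end{equation}
Note also that $\varphi(1-\Delta)\le2\Delta^{-2}$. We prove by induction on $s$ that
\begin{equation}\label{eq:invariant}
\lambda_1(f_s)\le1-\delta/2\qquad\text{and}\qquad\Phi(f_s)-\Phi(\bar f)\le2M\Delta^{-2}+2s.
\end{equation}

\emph{Base case.} Pass from $\bar f$ to $f_0$ by restoring the $M$ arguments one at a time. Every
intermediate polynomial has all its roots in $[0,1-\Delta]$. By interlacing, each restoration
increases $\Phi$ by at most the value of $\varphi$ at the new largest root, and hence by at most
$2\Delta^{-2}$. This proves \eqref{eq:invariant} for $s=0$.

Now assume \eqref{eq:invariant} for some $s<\lceil M/2\rceil$. Then $|R|>M/2$, and
\begin{equation}\label{eq:budget}
\Phi(f_s)-\Phi(\bar f)+2\le4M\Delta^{-2}.
\end{equation}

\emph{A safe position exists.} Write $\lambda_i=\lambda_i(f_s)$, and call the index $i$ near if
$1-\lambda_i\le\Delta/2$. By \eqref{eq:dominate}, every difference
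$\varphi(\lambda_i)-\varphi(\lambda_i(\bar f))$ is nonnegative. For a near index this difference is at
least $\varphi(\lambda_i)/2$, because $\varphi(1-\Delta/2)\ge2\varphi(1-\Delta)$. So \eqref{eq:budget}
implies
\[
\sum_{i\text{ near}}(1-\lambda_i)^{-1-\kappa}\le8M\Delta^{-2}.
\]
Since $1-\lambda_i\ge\delta/2$ for all $i$, it follows that
\[
\sum_{i\text{ near}}(1-\lambda_i)^{-2}\le16M\Delta^{-2}\delta^{\kappa-1}.
\]
By Lemma~\ref{lem:coupling} and $|R|>M/2$, some $e\in R$ has
\[
|a_e'(1)|\le32\Delta^{-2}\delta^{\kappa-1}+4\Delta^{-2}\le\frac{36\,\delta^\kappa}{\Delta^2\delta}
=\frac{\kappa^2}{4q\delta}.
\]
This is condition \eqref{eq:safe}. By Lemma~\ref{lem:step}, applied with $Y=\gamma X_e$, one of the
candidates $f^*$ examined by the algorithm has $\lambda_1(f^*)<1$ and $\Phi(f^*)\le\Phi(f_s)+1$.

\emph{The greedy choice keeps the gap.} By minimality and Lemma~\ref{lem:trunc},
\begin{equation}\label{eq:greedy}
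\tilde\Phi(f_{s+1})\le\tilde\Phi(f^*)\le\Phi(f^*)\le\Phi(f_s)+1.
\end{equation}
The same lemma gives $\tilde\Phi(\bar f)\ge\Phi(\bar f)-1$. Together with \eqref{eq:budget}, this yields
\[
\sum_i\Big(P(\lambda_i(f_{s+1}))-P(\lambda_i(\bar f))\Big)\le4M\Delta^{-2}.
\]
Each term is nonnegative by \eqref{eq:dominate}. Keeping only the first, we find
\[
P(\lambda_1(f_{s+1}))\le4M\Delta^{-2}+\varphi(1-\Delta)\le6m\Delta^{-2}.
\]
On the other hand, $P(1-\delta/2)\ge\varphi(1-\delta/2)-1\ge2^q-1\ge7m\Delta^{-2}$. As $P$ is increasing,
$\lambda_1(f_{s+1})<1-\delta/2$. Now Lemma~\ref{lem:trunc} and \eqref{eq:greedy} give
\[
\Phi(f_{s+1})\le\tilde\Phi(f_{s+1})+1\le\Phi(f_s)+2,
\]
which completes the induction.
\end{proof}

\begin{lemma}[Correctness]\label{lem:correct}
The output of Algorithm~\ref{alg:main} satisfies
$\lambda_1(\mu[X_1^*,\dots,X_m^*])\le(1+\eps)\lambda^*$.
\end{lemma}

\begin{proof}
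Initially $\lambda_1(\mu[B])=\lambda^*/t\le1$. By Lemma~\ref{lem:phase}, the largest root is at most $1$
after every phase. A phase replaces $|R|$ by $\lfloor|R|/2\rfloor$, so there are $J$ phases. At the end,
\[
B_e=\frac{(1-2\kappa)(1-\Delta)^J}{t}\,X_e^*\qquad\text{for every }e.
\]
Using \eqref{eq:scaling}, $(1-\Delta)^J\ge1-\kappa$, and $\kappa\le\eps/8\le1/8$, we obtain
\[
\lambda_1(\mu[X_1^*,\dots,X_m^*])\le\frac{1+\kappa}{1-3\kappa}\,\lambda^*\le(1+8\kappa)\lambda^*
\le(1+\eps)\lambda^*.\qedhere
\]
\end{proof}

\begin{lemma}[Running time]\label{lem:time}
Algorithm~\ref{alg:main} can be implemented in time $\exp((\log N/\eps)^{O(1/\eps)})$.
\end{lemma}

\begin{proof}
For the initialization, take $l=\lceil2k\ln(2n)\rceil$ and compute the power sum $\tau_l$ of
$\mu[\E X_1,\dots,\E X_m]$ by Lemma~\ref{lem:compute}. The roots are nonnegative, so
\[
\lambda^*\le\tau_l^{1/l}\le n^{1/l}\lambda^*\le e^{\kappa/2}\lambda^*.
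\]
Bisection finds a rational $t$ between $\tau_l^{1/l}$ and $(1+\kappa/4)\tau_l^{1/l}$. This is a valid
choice, since $e^{\kappa/2}(1+\kappa/4)\le1+\kappa$.

There are $m$ greedy steps, each with at most $N$ candidates. All matrices have bit length $\poly(N,k)$,
and the coefficients $\varphi_0,\dots,\varphi_K$ have bit length $\poly(N,K)$. By
Lemma~\ref{lem:compute}, each value of $\tilde\Phi$ is computed exactly in time $(2m)^K\poly(N,K)$.
Finally, $1/\delta=(144\,qJ^2k^4)^k$, so $l\le K=(k\log N)^{O(k)}$.
\end{proof}

Lemmas~\ref{lem:correct} and~\ref{lem:time} prove Theorem~\ref{thm:main}. Its last sentence follows from
Theorem~\ref{thm:mss}(1).

\appendix

\section{Applications of Theorem \ref{thm:main}}\label{app:applications}

The two reductions below are those of \cite{MSS15a,MSS15b}.

\subsection{Signings and lifts}

\begin{proof}[Proof of Corollary~\ref{cor:sign}]
Let $\mathbf e_v$ denote the coordinate vector of a vertex $v$. For each edge $uv$, take the summand
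$(\mathbf e_u+s_{uv}\mathbf e_v)(\mathbf e_u+s_{uv}\mathbf e_v)^T$, with an independent uniform sign
$s_{uv}$. For each vertex $v$, take the deterministic summand $(d-\deg v)\mathbf e_v\mathbf e_v^T$. These
matrices have rank at most one, and their sum is $dI+A_s$.

The expectation $\E\det(xI-A_s)$ is the matching polynomial of $G$ \cite{GG81}, and its largest root
satisfies $\rho(G)\le2\sqrt{d-1}\le d$ \cite{HL72}. By Theorem~\ref{thm:mss}(1),
$\lambda^*=d+\rho(G)\le2d$. Theorem~\ref{thm:main}, with accuracy $\eps/(2d)$, returns a signing with
\[
d+\lambda_{\max}(A_s)\le d+\rho(G)+\eps.
\]
If $G$ is bipartite, the spectrum of $A_s$ is symmetric about zero. The new eigenvalues of the $2$-lift
defined by $s$ are the eigenvalues of $A_s$ \cite{BL06}.
\end{proof}

A $2$-lift preserves bipartiteness and the maximum degree. The corollary can therefore be iterated to build a
tower of lifts over any bipartite graph, with no accumulation of the error $\eps$.

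\subsection{Weaver partitions}

\begin{proof}[Proof of Corollary~\ref{cor:weaver}]
Let $X_e=r\,(\mathbf e_j\mathbf e_j^T)\otimes u_eu_e^\dagger$, where $j\in[r]$ is uniform. Then
$\sum_e\E X_e\preceq I$ and $\tr\E X_e\le r\beta$. For the analysis, append further PSD matrices of trace at
most $r\beta$ so that the sum equals $I$. By Lemma~\ref{lem:one}(1), this cannot decrease the largest root.
Theorem~\ref{thm:mss}(2) then gives $\lambda^*\le(1+\sqrt{r\beta})^2$.

An outcome defines a partition $T_1,\dots,T_r$. The matrix $\sum_eX_e^*$ is block diagonal, with blocks
$r\sum_{e\in T_j}u_eu_e^\dagger$. Apply Theorem~\ref{thm:main} and divide by $r$.
\end{proof}

\section{Technical Estimates}\label{app:estimates}

\begin{lemma}
Let $0<\kappa<1$, $c=\sin(\pi\kappa)/\pi$ and $D>0$. Then
\begin{align}
c\int_0^\infty t^{-1-\kappa}\Big(\frac1D-\frac1{D+t}\Big)dt&=D^{-1-\kappa},\label{eq:int1}\\
c\int_0^\infty t^{-1-\kappa}\Big(\frac1{D^2}-\frac1{(D+t)^2}\Big)dt&=(1+\kappa)D^{-2-\kappa},\label{eq:int2}\\
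c\int_0^\infty\frac{t^{-\kappa}}{(D+t)^2}\,dt&=\kappa D^{-1-\kappa}.\label{eq:int3}
\end{align}
\end{lemma}

\begin{proof}
Euler's reflection formula gives $c\int_0^\infty t^{-\kappa}(D+t)^{-1}dt=D^{-\kappa}$. Dividing this identity
by $D$ gives \eqref{eq:int1}, and differentiating it in $D$ gives \eqref{eq:int3}. Differentiating
\eqref{eq:int1} in $D$ gives \eqref{eq:int2}.
\end{proof}

\begin{lemma}\label{lem:moments}
Let $\omega$ be a finitely supported positive measure on $(0,\infty)$, and let $\alpha_j=\int D^{-j}d\omega$.
If $j_1,\dots,j_l$ are positive integers with sum $q$, then
\[
\alpha_{j_1}\cdots\alpha_{j_l}\le\alpha_1^{l-1}\alpha_{q-l+1}.
\]
\end{lemma}

\begin{proof}
For $i,j\ge1$, the functions $D^{1-i}$ and $D^{1-j}$ are both nonincreasing. Hence
\[
0\le\iint\big(D_1^{1-i}-D_2^{1-i}\big)\big(D_1^{1-j}-D_2^{1-j}\big)
\frac{d\omega(D_1)\,d\omega(D_2)}{D_1D_2}=2\big(\alpha_1\alpha_{i+j-1}-\alpha_i\alpha_j\big).
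\]
Apply this inequality $l-1$ times.
\end{proof}

\end{document}
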